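\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem*{structure}{Structure of the paper}
\numberwithin{equation}{section}

\newcommand{\Q}{{\mathbf Q}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\FF}{{\mathbf F}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\so}{{\mathscr O}}
\newcommand{\sa}{{\mathscr A}}
\newcommand{\sx}{{\mathscr X}}
\newcommand{\sy}{{\mathscr Y}}
\newcommand{\sm}{{\mathscr M}}
\newcommand{\stt}{{\mathscr T}}
\newcommand{\ovk}{\overline{K}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
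\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pt}{{\rm pt}}

\begin{document}
\title[On the Kodaira problem in mixed characteristic]
{On the Kodaira problem in mixed characteristic: a formally liftable variety with no liftable cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that formal liftability does not imply algebraic liftability, even after passing to an arbitrary proper cover. For every prime $p$, there is a smooth projective fourfold over $\overline{\FF}_p$ that lifts to a formal scheme over the Witt vectors but is not the image of the special fiber of any proper flat scheme of mixed characteristic. The main step is to show that a map from a special fiber onto a blown-up abelian variety forces a fibration on the generic fiber. The same method gives liftable varieties all of whose smooth covers need arbitrarily large ramification in order to lift.
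\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $p$ be a prime, let $k=\overline{\FF}_p$, and let $W=W(k)$, $W_n=W/p^n$, $K_0=W[\frac1p]$. Fix an algebraic closure $\ovk$ of $K_0$. The letter $K$ stands for a finite extension of $K_0$ in $\ovk$, with ring of integers $\so_K$ and Galois group $G_K=\Gal(\ovk/K)$.

Lifting a smooth projective $k$-variety to characteristic $0$ takes two steps: one constructs a formal lift, and then one algebraizes it (see \cite{Ill}). Serre \cite{Ser} showed that the first step can be impossible. Van Dobben de Bruyn \cite{vDdB} showed that it does not always help to replace the variety by a bigger one: he constructed a surface that is not rationally dominated by any smooth proper variety that lifts. His surface has ample canonical bundle, so a formal lift of it would be algebraizable. Hence it, too, is obstructed at the first step.

We are concerned here with the second step. Abelian varieties and K3 surfaces have formal lifts that are not algebraizable, but they also have lifts that are \cite{NO}, \cite{Del}. One can ask whether this is a general phenomenon, at least if one is allowed to pass to a cover:
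\begin{center}
{\em is every formally liftable variety the image of an algebraically liftable one?}
\end{center}
Rigid analytic varieties with projective reduction have been proposed as $p$-adic analogs of K\"ahler manifolds (see \cite{HL}, and \cite{Pet}, \cite{PZ} for tests of this analogy). From that point of view, the question is a weak arithmetic form of Kodaira's problem on deforming K\"ahler manifolds to projective ones, which Voisin \cite{Voi} solved in the negative. We show that the answer is negative as well, with no restriction on the dimension or the singularities of the cover.

\subsection{Main results}
\subsubsection{Formal lifts}
A {\em cover} of a proper $k$-variety $X$ is a proper $k$-scheme $Y$ together with a surjective $k$-morphism $Y_{\rm red}\to X$. If $R$ is a local ring with residue field $k$, a {\em lift} of $Y$ over $R$ is a proper flat $R$-scheme\footnote{Covers and lifts may also be taken to be algebraic spaces. Our first step is to apply Chow's lemma, which holds in that generality \cite[IV.3.1]{Knu}.} with special fiber $Y$. A {\em formal lift} over $W$ is a compatible system of lifts over the rings $W_n$.

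\begin{theorem}{\rm (Formal versus algebraic lifts)}\label{main}
For every $p$ and every $d\geq 4$, there is a smooth projective variety $X$ of dimension $d$ over $k$ such that:
\begin{enumerate}
\item $X$ has a formal lift over $W$.
\item If a cover of $X$ lifts over a noetherian local ring $R$ with residue field $k$, then $p$ is nilpotent in~$R$.
\end{enumerate}
\end{theorem}

Thus $X$ is the reduction of a smooth proper rigid analytic variety over $K_0$, and it has a projective lift over every $W_n$. Yet no alteration of $X$ and no nilpotent thickening of $X$ lifts to characteristic~$0$. In particular, for any embedding $X\subset\PP^N_k$, no flat closed subscheme of $\PP^N_{\so_K}$ has a special fiber with support~$X$.

\subsubsection{Ramification}
When an algebraic lift does exist, passing to a cover need not remove the ramification of the base.

\begin{theorem}{\rm (Unbounded ramification)}\label{ram}
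For every $p$ and every $r\geq1$, there is a smooth projective variety $X$ over $k$ such that:
\begin{enumerate}
\item $X$ has a smooth projective lift over the ring of integers of a finite extension of $K_0$.
\item If a cover of $X$ has a lift over $\so_K$ with geometrically irreducible generic fiber, then $2^r$ divides $[K:K_0]$.
\end{enumerate}
\end{theorem}

The irreducibility in (2) is automatic for smooth connected covers. It cannot be dropped in general, since a proper flat $\so_K$-scheme is also a proper flat $W$-scheme.

\subsubsection{Transfer to abelian varieties}
Both theorems come from a single statement. Call $(A,\alpha)$ a {\em good pair} if $A$ is an abelian variety of dimension $g\geq2$ over $k$ and $\alpha$ is an endomorphism of $A$ such that $\alpha$ and $\alpha-1$ are isogenies of degree prime to $p$. Following Voisin, we attach to it a blow-up $X(A,\alpha)$ of $A\times A$ (see Section~\ref{construction}).

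\begin{theorem}{\rm (Transfer theorem)}\label{transfer}
Let $(A,\alpha)$ be a good pair of dimension $g$. The variety $X=X(A,\alpha)$ is smooth and projective of dimension $2g$, and:
\begin{enumerate}
\item If $(A,\alpha)$ lifts formally over $W$, then so does $X$. If $(A,\alpha)$ lifts to an abelian scheme with endomorphism over $\so_K$, then $X$ has a smooth projective lift over $\so_K$.
\item If a cover of $X$ has a lift over $\so_K$ with geometrically irreducible generic fiber, then there is an abelian variety $A'$ of dimension $g$ over $K$ with an embedding $\Q[\alpha]\hookrightarrow\End_K(A')\otimes\Q$.
\end{enumerate}
\end{theorem}

\begin{remark}
Surjective morphisms cannot be replaced by dominant rational maps in Theorem~\ref{main}, since every variety is birational to a hypersurface and hypersurfaces lift. We do not decide whether every formally liftable variety is rationally dominated by a {\em smooth} proper variety that lifts algebraically. Our examples are, being birational to products of abelian varieties and projective spaces. We also do not know whether Theorem~\ref{main} holds for $d=2$ or $3$.
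\end{remark}

\subsection{Proof of Theorems \ref{main}, \ref{ram}, and \ref{transfer}}
The first two theorems follow from the third by choosing the pair $(A,\alpha)$. For Theorem~\ref{main}, $A$ is a supersingular abelian surface and $\Q[\alpha]$ is a quartic field that acts on no abelian surface in characteristic $0$. For Theorem~\ref{ram}, $\Q[\alpha]$ is a CM field all of whose CM types have a highly ramified reflex field.

The essential point is claim (2) of Theorem~\ref{transfer}. We may assume that the geometric generic fiber $Z$ of the lift is smooth and projective, and we view it as a complex variety. The variety $X$ has four maps onto the blow-up of $A$ at the origin. They give four subspaces $V_1,\dots,V_4$ of $H^1(Z,\CC)$ whose relative position encodes $\alpha$. These subspaces come from $\ell$-adic cohomology, and we have to show that they are rational and compatible with the Hodge decomposition. This is done in three steps.

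(i) {\em A Hodge class.} The top exterior power of $V_i$ is spanned by a class $\omega_i$ which is also a power of the class of an exceptional divisor. These two expressions together force $\omega_i$ to be a linear combination of Hodge classes (Lemma~\ref{hodge}).

(ii) {\em A fibration.} Intersection numbers with $\omega_i$ can be computed on the special fiber, where they are rational and nonnegative. We deduce that $V_i$ is pulled back along a map from $Z$ to an abelian variety whose image has dimension exactly $g$ (Proposition~\ref{fibration}).

(iii) {\em A group law.} The bases of these fibrations may have much more cohomology than $A$. However, the linear relation between $V_1,V_2,V_3$ produces a group law, and this cuts the cohomology down to the right size (Lemma~\ref{web}).

\begin{remark}
The blow-up, and the idea of encoding an endomorphism by four subspaces, are Voisin's \cite{Voi}. She recognizes the subspaces inside the full cohomology algebra of the blow-up. Here that algebra is only a subalgebra of $H^*(Z,\CC)$, about which nothing else is known, and steps (i)--(iii) replace her argument. Van Dobben de Bruyn \cite{vDdB} also uses endomorphisms that do not lift. He lifts maps to curves of genus at least $2$ by means of fundamental groups of smooth covers; our varieties have no such maps. The use of cup products of one-forms to find fibrations goes back to Castelnuovo and de Franchis, and to Catanese \cite{Cat}. Formal abelian schemes with many endomorphisms that are not algebraizable appear in \cite{CCO} and \cite{Pet}.
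\end{remark}

\begin{structure}
Section~\ref{complex} contains the complex Hodge theory. In Section~\ref{special} we combine it with specialization to construct fibrations on the generic fiber. Theorem~\ref{transfer} is proved in Section~\ref{voisin}, and Theorems~\ref{main} and~\ref{ram} in Section~\ref{examples}.
\end{structure}

\subsubsection*{Notation and conventions}
Varieties are integral. We fix a prime $\ell\neq p$, an embedding $\Q_\ell\subset\CC$, and an isomorphism of fields $\ovk\simeq\CC$. The roots of unity $\exp(2\pi i/\ell^n)$ lie in $W$, and we use them to trivialize $\Z_\ell(1)$ on all $W$-schemes.

We write $H^*(-)$ for \'etale cohomology with coefficients in $\Q_\ell$. For a variety $Z$ over $\ovk=\CC$, we write $H^*(Z,\Q)$ and $H^*(Z,\CC)$ for singular cohomology. We have
$$H^*(Z,\Q)\subset H^*(Z,\Q)\otimes\Q_\ell=H^*(Z)\subset H^*(Z,\CC),$$
compatibly with cup products, cycle classes, and the trace maps $\int$. A {\em Hodge class} is a rational class of type $(c,c)$.

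\section{One-forms on complex varieties}\label{complex}
In this section $Z$ is a smooth projective variety over $\CC$. We prove the two Hodge-theoretic lemmas needed for steps (i) and (iii). We use throughout that a holomorphic form on $Z$ is zero as soon as its cohomology class is.

\subsection{Preliminaries}
By a {\em substructure} we mean a rational sub-Hodge structure $U$ of $H^1(Z,\Q)$. There is a unique quotient $B_U$ of $\Alb(Z)$ by an abelian subvariety such that the induced map $u:Z\to B_U$ identifies $H^1(B_U,\Q)$ with $U$.

The {\em rank} $\rk U$ is the dimension of the subspace of the cotangent space spanned by the forms of $U^{1,0}$ at a general point of $Z$. By generic smoothness, for any morphism $v:Z\to B$ to an abelian variety,
\begin{equation}\label{dimrank}
\dim v(Z)=\rk v^*H^1(B,\Q).
\end{equation}

\begin{lemma}\label{rank}
Let $U$ and $U'$ be substructures.
\begin{enumerate}
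\item If $x_1,\dots,x_m\in U_\CC$ have a nonzero product, then $m\leq2\rk U$.
\item We have $\rk(U+U')\leq\rk U+\rk U'$. If equality holds, then $U\cap U'=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The product in (1) is pulled back from $u(Z)$, which has dimension $\rk U$. The inequality in (2) is clear. In the case of equality, the spans of $U^{1,0}$ and $U'^{1,0}$ at a general point meet only in $0$. Hence every form of $(U\cap U')^{1,0}$ vanishes on a dense open set, and $U\cap U'=0$.
\end{proof}

\subsection{A criterion for Hodge classes}
In the next lemma the subspace $V$ is arbitrary: it need not be rational or real, nor compatible with the Hodge decomposition.

\begin{lemma}\label{hodge}
Let $c\geq2$, let $V\subset H^1(Z,\CC)$ be a subspace, and let $e\in H^2(Z,\CC)$ satisfy $eV=0$. Assume that $\omega\in H^{2c}(Z,\CC)$ is both a scalar multiple of $e^c$ and a product of $2c$ elements of $V$. Then $\omega$ is a $\CC$-linear combination of Hodge classes.
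\end{lemma}
\begin{proof}
We show first that
\begin{equation}\label{half}
\omega^{a,b}=0\quad\text{for }a>c.
\end{equation}
Let $P$ be the image of $V$ under the projection to $H^{1,0}$. There are two cases.

$\bullet$ Assume that $P$ spans a space of dimension $\leq2$ at a general point of $Z$. Then the product of any three elements of $P$ is zero. Since $\omega$ is a product of elements of $V$, we get $\omega^{a,b}=0$ for $a>2$. This gives \eqref{half} because $c\geq2$.

$\bullet$ Assume that $P$ spans a space of dimension $\geq3$ at a general point. The $(3,0)$-component of the relation $eV=0$ says that $e^{2,0}\wedge\eta=0$ for all $\eta\in P$, and this is an identity of holomorphic forms. An alternating $2$-form killed by wedging with each of three independent covectors is zero. Hence $e^{2,0}=0$. Then $e^c=(e^{1,1}+e^{0,2})^c$, and \eqref{half} follows.

Now let ${\rm Aut}(\CC)$ act on $H^*(Z,\CC)=H^*(Z,\Q)\otimes\CC$ through the coefficients. For every $\sigma\in{\rm Aut}(\CC)$, the triple $(\sigma V,\sigma e,\sigma\omega)$ satisfies the hypotheses of the lemma. So \eqref{half} holds for $\sigma\omega$ and for its complex conjugate, which means that $\sigma\omega$ is of type $(c,c)$. The span of the classes $\sigma\omega$ is therefore contained in $H^{c,c}$. It is stable under ${\rm Aut}(\CC)$, hence defined over $\Q$. Thus it is spanned by Hodge classes, and it contains~$\omega$.
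\end{proof}

\subsection{Three fibrations}
\begin{lemma}\label{web}
Let $M_1,M_2,M_3$ be substructures of rank $g$ with pairwise intersections equal to zero. Assume that each is contained in the sum of the other two and that $\rk(M_1+M_2)=2g$. Then $\dim_\Q M_i=2g$ for $i=1,2,3$.
\end{lemma}
\begin{proof}
The hypotheses say that $M_3\subset M_1\oplus M_2$ is the graph of an isomorphism of Hodge structures $\tau:M_1\to M_2$. Set $B=B_{M_1}$. It suffices to show that $\dim B=g$.

For a suitable integer $N>0$, there are morphisms $u_1,u_2:Z\to B$ that induce the maps $N$ and $N\tau$ on $H^1(B,\Q)=M_1$. The images of $u_1^*$, $u_2^*$, $(u_1+u_2)^*$ are $M_1$, $M_2$, $M_3$. By \eqref{dimrank}, the varieties $S_1=u_1(Z)$, $S_2=u_2(Z)$, and $S_3=(u_1+u_2)(Z)$ have dimension $g$, and the image of $(u_1,u_2)$ has dimension $2g$. That image is therefore all of $S_1\times S_2$, and $S_1+S_2=S_3$.

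For $s\in S_2$, the inclusion $S_1+s\subset S_3$ is an equality, by dimension. Hence $S_1$ is stable under translation by the abelian subvariety $B'$ generated by $S_2-S_2$. The map $Z\to B/B'$ induced by $u_2$ is constant, while $u_2^*$ is injective on $H^1(B,\Q)$. So $B'=B$ and $S_1=B$, as required.
\end{proof}

\section{Fibrations on the generic fiber}\label{special}
In this section $\sy$ is a projective flat $\so_K$-scheme whose geometric generic fiber $Z$ is smooth and connected of dimension $n$. We make no assumption on its special fiber $Y$. We show that a map from $Y_{\rm red}$ onto a blown-up abelian variety gives rise to a fibration of $Z$.

\subsection{Specialization}
Since $\so_K$ is strictly henselian, proper base change gives a ring homomorphism
$$\spe:H^*(Y_{\rm red})=H^*(Y)\simeq H^*(\sy)\to H^*(Z).$$
Its image is fixed by $G_K$. Let $h$ be the first Chern class of an ample line bundle on $\sy$.

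Let $M\subset Z$ be a closed subvariety of dimension $m$. It is defined over a finite extension $K'$ of $K$, and its closure $\sm$ in $\sy_{\so_{K'}}$ is flat over $\so_{K'}$. We write $M_0$ for the special fiber of $\sm$. It is a closed subscheme of $Y$ of pure dimension $m$.

Let $s:Y_{\rm red}\to S$ be a morphism to a smooth projective $k$-variety of dimension $c$. We set
$$\omega_s:=\spe(s^*[\pt])\in H^{2c}(Z).$$

\begin{lemma}{\rm (Positivity)}\label{positive}
Let $M\subset Z$ be a closed subvariety of dimension $m\geq c$. Then $\int_M\omega_sh^{m-c}$ is a nonnegative rational number. It is nonzero if and only if $s(M_0)=S$.
\end{lemma}
\begin{proof}
The trace map of the proper flat morphism $\sm\to\Spec\so_{K'}$ commutes with base change \cite[XVIII, Th.~2.9]{SGA4}. Hence, if $\sum m_jC_j$ is the cycle of $M_0$, we have
$$\int_M\omega_sh^{m-c}=\sum_jm_j\int_{C_j}s^*[\pt]\cdot h^{m-c}.$$
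Let $H$ be a very ample divisor on $S$. The class $[\pt]$ is a positive rational multiple of $H^c$. The intersection number $(s^*H)^c\cdot h^{m-c}\cdot C_j$ is a positive integer if $s(C_j)=S$, and it is zero otherwise. The lemma follows.
\end{proof}

In particular, if $s$ is surjective, then $n\geq c$ and $\omega_s\neq0$.

\subsection{Maps to a blown-up abelian variety}
Call a substructure $U\subset H^1(Z,\Q)$ {\em stable} if $U\otimes\Q_\ell$ is stable under $G_K$. Sums and intersections of stable substructures are stable. An abelian subvariety of $\Alb(Z)$ is determined by its rational Tate module. Hence, if $U$ is stable, $B_U$ descends to a quotient of the Albanese variety of $\sy_K$.

\begin{proposition}\label{fibration}
Let $A$ be an abelian variety over $k$ of dimension $g$, with $2\leq g<n$, and let $\widetilde A$ be its blow-up at the origin. Let $\tilde s:Y_{\rm red}\to\widetilde A$ be a surjective morphism and let $s:Y_{\rm red}\to A$ be the induced map. Then $\spe(s^*H^1(A))$ is contained in $U_\CC$, for a stable substructure $U$ of rank~$g$.
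\end{proposition}
\begin{proof}
Let $V\subset H^1(Z,\CC)$ be the span of $\spe(s^*H^1(A))$, and set $\omega=\omega_s$. This class is nonzero by Lemma~\ref{positive}. It is a product of $2g$ elements of $V$, because $H^{2g}(A)=\bigwedge^{2g}H^1(A)$.

(i) {\em The class $\omega$.} Let $E\simeq\PP^{g-1}$ be the exceptional divisor of $\widetilde A$. We have $[E]\cdot H^1(\widetilde A)=0$, since $H^1(E)=0$, and $[E]^g=(-1)^{g-1}[\pt]$. Hence $e=\spe(\tilde s^*[E])$ satisfies
$$eV=0,\qquad\omega=(-1)^{g-1}e^g.$$
By Lemma~\ref{hodge}, $\omega$ is a $\CC$-linear combination of Hodge classes.

(ii) {\em Definition of $U$.} The class
$$\gamma:=\omega h^{n-g-1}\in H^{2n-2}(Z)$$
is fixed by $G_K$, and it is a $\CC$-linear combination of Hodge classes as well. By Lemma~\ref{positive}, its integral over every prime divisor of $Z$ is rational. Now, the Hodge classes of degree $2$ are spanned by classes of divisors. They are in perfect duality with the Hodge classes of degree $2n-2$, by Poincar\'e duality and the semisimplicity of polarizable Hodge structures. It follows that $\gamma$ is itself a Hodge class. Therefore
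$$U:=\Big\{x\in H^1(Z,\Q):\ \int_Zxy\gamma=0\ \text{ for all }y\in H^1(Z,\Q)\Big\}$$
is a stable substructure. Since $\omega V=0$, we have $V\subset U_\CC$. Since $\omega\neq0$, Lemma~\ref{rank} gives $\rk U\geq g$.

(iii) {\em The rank of $U$.} Let $M\subset Z$ be the intersection of $n-g$ general very ample divisors whose classes are multiples of $h$. By Bertini's theorem it is a variety of dimension $g$. The number $\int_M\omega$ is a positive multiple of $\int_Z\omega h^{n-g}$. Applying Lemma~\ref{positive} first to $Z$ and then to $M$, we get $s(M_0)=A$.

Suppose that $\rk U>g$, and let $u:Z\to B_U$ be the natural map. By \eqref{dimrank}, $u(M)$ is strictly contained in $u(Z)$. So there is a hypersurface section $\Theta$ of $B_U$ that contains $u(M)$ but not $u(Z)$. Write $u^*\Theta=\sum d_jD_j$, with $D_j$ prime and $d_j>0$. The class of $u^*\Theta$ is a sum of products of two elements of $U$. By the definition of $U$,
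$$0=\int_Z[u^*\Theta]\,\gamma=\sum_jd_j\int_{D_j}\omega h^{n-1-g}.$$
All terms on the right are nonnegative, by Lemma~\ref{positive}. One of the $D_j$ contains $M$. For this $j$ the special fiber $(D_j)_0$ contains $M_0$ and hence maps onto $A$, so the corresponding term is positive. This is a contradiction, and $\rk U=g$.
\end{proof}

\section{The transfer theorem}\label{voisin}
We now define the varieties $X(A,\alpha)$ and prove Theorem~\ref{transfer}.

\subsection{Voisin's blow-up}\label{construction}
Let $R$ be one of the rings $W_n$, $n\geq 1$, or $\so_K$. Let $(\sa,\alpha)$ be an abelian scheme with endomorphism over $R$ whose special fiber is a good pair. Set $\stt=\sa\times_R\sa$ and define $\pi_i:\stt\to\sa$ by
$$\pi_1(x,y)=x,\quad\pi_2(x,y)=y,\quad\pi_3(x,y)=x+y,\quad\pi_4(x,y)=x+\alpha y.$$
The kernel $\Gamma_i$ of $\pi_i$ is isomorphic to $\sa$. For $i\neq j$, the map $(\pi_i,\pi_j):\stt\to\sa\times_R\sa$ is an isogeny of degree $1$, $\deg\alpha$, or $\deg(\alpha-1)$, hence is \'etale. Thus $\Gamma_i$ and $\Gamma_j$ meet transversally, along finitely many torsion sections of order prime to $p$.

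Let $\Sigma$ be the union of all these sections. Distinct torsion sections of order prime to $p$ are disjoint, so $\Sigma$ is \'etale over $R$. For the same reason, each section in $\Sigma$ is either contained in $\Gamma_i$ or disjoint from it. Let $\stt'$ be the blow-up of $\stt$ along $\Sigma$. The strict transform $\Gamma_i'\subset\stt'$, that is, the blow-up of $\Gamma_i$ along $\Sigma\cap\Gamma_i$, is smooth over $R$. By transversality, the four $\Gamma_i'$ are disjoint. We define
$$X(\sa,\alpha):=\text{the blow-up of $\stt'$ along $\Gamma_1'\sqcup\dots\sqcup\Gamma_4'$}.$$

All centers are smooth over $R$. Hence $X(\sa,\alpha)$ is smooth and proper over $R$, and its formation commutes with base change. It is projective if $\sa$ is, which is always the case over $k$ and over $\so_K$. This proves claim (1) of Theorem~\ref{transfer}.

Take now $R=k$ and $X=X(A,\alpha)$. On $\stt'$, the ideal generated by that of $\Gamma_i=\pi_i^{-1}(0)$ is the product of the ideal of $\Gamma_i'$ and an invertible ideal. So it becomes invertible on $X$. By the universal property of blow-ups, $\pi_i$ lifts to a surjective morphism
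\begin{equation}\label{qi}
q_i:X\to\widetilde A,\qquad i=1,\dots,4.
\end{equation}

\subsection{Proof of claim (2) of Theorem \ref{transfer}}
Let $\sy$ be a proper flat $\so_K$-scheme with geometrically irreducible generic fiber and special fiber $Y$. Let $f:Y_{\rm red}\to X$ be surjective.

\subsubsection{Reduction to a smooth generic fiber}
By flatness, $\sy$ is irreducible, and we may assume that it is reduced. By Chow's lemma, we may assume that it is projective. Choose a projective resolution of singularities $Z_K\to\sy_K$, embed $Z_K$ in $\sy_K\times\PP^N$, and replace $\sy$ by the closure of $Z_K$ in $\sy\times\PP^N$. Each of these operations replaces $\sy$ by a proper flat $\so_K$-scheme that surjects onto it, so the special fiber is still a cover of $X$. We are now in the situation of Section~\ref{special}, with the same field $K$, and $n\geq\dim X=2g>g$.

\subsubsection{The four subspaces}
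Let $t:Y_{\rm red}\to A\times A$ be the map induced by $f$. For $i=1,\dots,4$, set
$$\rho_i:=\spe\circ\,t^*\pi_i^*:H^1(A)\otimes_{\Q_\ell}\CC\to H^1(Z,\CC),$$
and let $V_i$ be the image of $\rho_i$. We have
\begin{equation}\label{relations}
\rho_3=\rho_1+\rho_2,\qquad\rho_4=\rho_1+\rho_2\alpha^*.
\end{equation}

Let $V=V_1+V_2$. Since $t$ is surjective, $\omega_t\neq0$. This says that $V$ has dimension $4g$ and that the product of the elements of a basis of $V$ is nonzero. Since the maps $(\pi_i,\pi_j)$ are isogenies, each $V_i$ has dimension $2g$ and $V=V_i\oplus V_j$ for $i\neq j$. By Lemma~\ref{rank}(1), every substructure $U$ satisfies
\begin{equation}\label{lower}
\dim_\CC(U_\CC\cap V)\leq2\rk U.
\end{equation}

Apply Proposition~\ref{fibration} to the maps $q_if$, with $q_i$ as in \eqref{qi}. We obtain stable substructures $U_1,\dots,U_4$ of rank $g$ with $V_i\subset U_{i,\CC}$. For $i\neq j$, the inequality \eqref{lower} gives $\rk(U_i+U_j)\geq2g$. By Lemma~\ref{rank}(2),
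$$U_i\cap U_j=0.$$

\subsubsection{Rationality}
Consider the stable substructures
$$M_1=U_1\cap(U_2+U_3),\quad M_2=U_2\cap(U_1+U_3),\quad M_3=U_3\cap(U_1+U_2).$$
We check the hypotheses of Lemma~\ref{web}. The pairwise intersections are zero. If $x_1+x_2+x_3=0$ with $x_i\in U_i$, then $x_i\in M_i$ for all $i$; hence each $M_i$ is contained in the sum of the other two. Each of $V_1,V_2,V_3$ is also contained in the sum of the other two, so $V_i\subset M_{i,\CC}$. From \eqref{lower} and the inclusions $M_i\subset U_i$ we get $\rk M_i=g$ and $\rk(M_1+M_2)=2g$.

Lemma~\ref{web} now gives $\dim_\Q M_i=2g$, that is,
$$M_{i,\CC}=V_i,\qquad i=1,2,3.$$
Set $M_4=U_4\cap(M_1\oplus M_2)$. Then $M_{4,\CC}=U_{4,\CC}\cap V$ contains $V_4$ and meets $V_2$ only in $0$. Hence $M_{4,\CC}=V_4$ as well.

\subsubsection{The abelian variety $A'$}
By \eqref{relations}, the substructures $M_3$ and $M_4$ of $M_1\oplus M_2$ are the graphs of morphisms of Hodge structures $\tau_3,\tau_4:M_1\to M_2$, and after tensoring with $\CC$ we have
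$$\tau_3\rho_1=\rho_2,\qquad\tau_4\rho_1=\rho_2\alpha^*.$$
Thus $\tau_3$ is invertible, and $\beta=\tau_3^{-1}\tau_4$ is an endomorphism of the Hodge structure $M_1$ with $\beta\rho_1=\rho_1\alpha^*$. In particular, $\beta$ and $\alpha$ have the same minimal polynomial.

Since $M_1$ is stable, $B_{M_1}$ descends to an abelian variety $A'$ of dimension $g$ over $K$. The map $\beta$ is induced by an element of $\End(A'_{\ovk})\otimes\Q$. The group $G_K$ acts trivially on $H^1(A'_{\ovk})=M_1\otimes\Q_\ell$, because this space lies in the image of $\spe$. So $\beta$ commutes with $G_K$ and is defined over $K$. This finishes the proof of Theorem~\ref{transfer}.\qed

\section{Two families of good pairs}\label{examples}
It remains to choose the pairs $(A,\alpha)$ that give Theorems~\ref{main} and~\ref{ram}.

\subsection{A pair that lifts only formally}
\subsubsection{The quartic field}
Let $p'\neq p$ be a prime. Choose a monic quartic polynomial in $\Z[x]$ that is irreducible modulo $p$ and is the product of a linear factor and an irreducible cubic modulo $p'$. After adding a large multiple of $pp'$ to its constant term, we may assume that it has no real root. Let $\alpha$ be a root and let $F=\Q(\alpha)$.

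The field $F$ is totally imaginary and $p$ is inert in it. The elements $\alpha$ and $\alpha-1$ are units at~$p$. The Galois group of the polynomial contains a $4$-cycle and a $3$-cycle, so it is $S_4$. Hence $F$ has no quadratic subfield.

\subsubsection{Existence and nonexistence of lifts}
The next two lemmas are classical; we recall their proofs.

\begin{lemma}\label{noalg}
There is no complex abelian surface $A'$ with an embedding $F\hookrightarrow\End(A')\otimes\Q$.
\end{lemma}
\begin{proof}
Suppose that there is one, and set $D=\End(A')\otimes\Q$. The space $H_1(A',\Q)$ has dimension $1$ over $F$, so $F$ is its own commutant in $D$. The center of $D$ is thus a subfield of $F$, and it is equal to $F$ or to $\Q$.

In the first case $D=F$. The Rosati involution is positive, so $F$ is totally real or CM \cite[\S21]{Mum}. Both are excluded, since a quartic CM field has a quadratic subfield.

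In the second case the semisimple algebra $D$ is central simple over $\Q$. It contains a field of degree $4$, so $D\otimes\CC$ is a matrix algebra of size at least $4$. Such an algebra cannot act on the $2$-dimensional space ${\rm Lie}(A')$.
\end{proof}

\begin{lemma}\label{formal}
There is an abelian surface $A$ over $k$ with an action of $\so_F$ that lifts, together with this action, to a formal abelian scheme over $W$.
\end{lemma}
\begin{proof}
Let $A_0$ be the square of a supersingular elliptic curve. Then $\End(A_0)\otimes\Q=M_2(Q)$, where $Q$ is the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. The local degrees of $F$ at $p$ and at $\infty$ are even, so $F$ splits $Q$. Since $[F:\Q]=4$, it follows that $F$ embeds in $M_2(Q)$.

Choose $N>0$ with $N\so_F\subset\End(A_0)$, and a $\Z$-basis $b_1,\dots,b_4$ of $\so_F$. The image $A$ of the map $(Nb_j)_j:A_0\to A_0^4$ is isogenous to $A_0$. It is stable under the action of $\so_F$ on $A_0^4$ by the matrices of multiplication in this basis.

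Assume that $A$ has been lifted, with its $\so_F$-action, to an abelian scheme $\sa_n$ over $W_n$. Give the square-zero kernel of $W_{n+1}\to W_n$ the trivial divided powers, and let $\mathbb D$ be the value on $W_{n+1}$ of the Dieudonn\'e crystal of $\sa_n$. By Grothendieck--Messing theory \cite[Ch.~V]{Mes}, lifting $\sa_n$ with its action amounts to lifting the Hodge filtration of $\mathbb D\otimes W_n$ to an $\so_F$-stable direct summand of $\mathbb D$. Since $p$ is unramified in $F$, the ring $\so_F\otimes W_{n+1}$ is a product of copies of $W_{n+1}$. Both $\mathbb D$ and the Hodge filtration decompose accordingly, and it suffices to lift a direct summand of a free module in each factor. This is always possible, and we conclude by induction on $n$.
\end{proof}

\subsubsection{Proof of Theorem \ref{main}}
Take $A$ as in Lemma~\ref{formal}. The degrees of $\alpha$ and $\alpha-1$ on $A$ are their norms, which are prime to $p$. So $(A,\alpha)$ is a good pair. Set
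$$X=X(A,\alpha)\times\PP^{d-4}.$$
It has a formal lift over $W$, by Lemma~\ref{formal} and Theorem~\ref{transfer}(1).

Suppose that a cover $Y$ of $X$ has a lift $\sy$ over a noetherian local ring $R$ with residue field $k$ in which $p$ is not nilpotent. Then $Y$ is also a cover of $X(A,\alpha)$. The completion $\widehat R$ is a quotient of a power series ring over $W$, and $\widehat R[\frac1p]\neq0$. A maximal ideal of $\widehat R[\frac1p]$ gives a local homomorphism $R\to\so_K$, for some $K$, which is the identity on residue fields. After base change, we may assume that $R=\so_K$.

Enlarging $K$, we may also assume that the irreducible components of $\sy_K$ are geometrically irreducible. Their reduced closures are flat over $\so_K$, and they cover $\sy$ because $\sy$ is flat. Since $X(A,\alpha)$ is irreducible, the special fiber of one of them maps onto it. By Theorem~\ref{transfer}(2), the field $F$ acts, up to isogeny, on an abelian surface over $K\subset\CC$. This contradicts Lemma~\ref{noalg}.\qed

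\subsection{Pairs that need ramification}
\subsubsection{The CM field}
Fix $r\geq1$. We choose a CM field $F'$ of degree $2^r$ such that $L:=F'\otimes_\Q K_0$ is a cyclic field extension of $K_0$, as follows.

$\bullet$ If $p=2$, we take $F'=\Q(\zeta-\zeta^{-1})$, for a root of unity $\zeta$ of order $2^{r+2}$. This field is imaginary, cyclic of degree $2^r$, and totally ramified at $2$.

$\bullet$ If $p$ is odd, we choose, by weak approximation, a totally real field of degree $2^{r-1}$ that is totally ramified at $p$, and in it a totally negative element that is a uniformizer at $p$. We get $F'$ by adjoining a square root of this element. The extension $L/K_0$ is totally and tamely ramified, hence cyclic.

Let $F''$ be a real quadratic field in which $p$ is inert, and let $F=F'F''$. This is a CM field of degree $2^{r+1}$. We have $F\otimes_\Q K_0=L\times L$, and the complex conjugation of $F$ acts on each factor as the unique element of order $2$ of $\Gal(L/K_0)$. The field $F$ has a single prime above $p$, with residue field $\FF_{p^2}$. Choose $\alpha\in\so_F$ that generates $F$ and whose residue is different from $0$ and $1$.

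\subsubsection{Proof of Theorem \ref{ram}}
Take an abelian variety of dimension $g=2^r$ over $\overline\Q\subset\ovk$ with complex multiplication by $\so_F$. It has potentially good reduction \cite{ST}. So it extends, with its action, to an abelian scheme over the ring of integers of a finite extension of $K_0$. Let $A$ be the special fiber. Then $(A,\alpha)$ is a good pair, and $X=X(A,\alpha)$ satisfies claim (1) by Theorem~\ref{transfer}(1).

Assume that a cover of $X$ has a lift over $\so_K$ with geometrically irreducible generic fiber. By Theorem~\ref{transfer}(2), $F$ acts, up to isogeny, on an abelian variety $A'$ of dimension $g$ over $K$. Let $\Phi\subset\Hom(F,\ovk)$ be the set of characters by which $F$ acts on ${\rm Lie}(A')\otimes_K\ovk$. It is stable under $G_K$. It is a CM type, so the complex conjugation of $F$ sends it to its complement.

The group $G_K$ acts on $\Hom(F,\ovk)$ through its image in $\Gal(L/K_0)$, which is a subgroup of a cyclic $2$-group. If this image were nontrivial, it would contain the element of order $2$. That element acts as the complex conjugation of $F$, and so does not preserve $\Phi$. Hence the image is trivial. This means that $L\subset K$, and $2^r$ divides $[K:K_0]$.\qed

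\begin{thebibliography}{99}

\bibitem{SGA4} M.~Artin, A.~Grothendieck, J.-L.~Verdier, {\em Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}. Lecture Notes in Math. 305, Springer, 1973.

\bibitem{Cat} F.~Catanese, {\em Moduli and classification of irregular Kaehler manifolds (and algebraic varieties) with Albanese general type fibrations}. Invent. Math. 104 (1991), 263--289.

\bibitem{CCO} C.-L.~Chai, B.~Conrad, F.~Oort, {\em Complex multiplication and lifting problems}. Math. Surveys Monogr. 195, Amer. Math. Soc., 2014.

\bibitem{Del} P.~Deligne, {\em Rel\`evement des surfaces K3 en caract\'eristique nulle}. In: Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981, 58--79.

\bibitem{vDdB} R.~van Dobben de Bruyn, {\em A variety that cannot be dominated by one that lifts}. Duke Math. J. 170 (2021), 1251--1289.

\bibitem{HL} D.~Hansen, S.~Li, {\em Line bundles on rigid varieties and Hodge symmetry}. Math. Z. 296 (2020); arXiv:1708.08506.

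\bibitem{Ill} L.~Illusie, {\em Grothendieck's existence theorem in formal geometry}. In: Fundamental algebraic geometry, Math. Surveys Monogr. 123, Amer. Math. Soc., 2005, 179--233.

\bibitem{Knu} D.~Knutson, {\em Algebraic spaces}. Lecture Notes in Math. 203, Springer, 1971.

\bibitem{Mes} W.~Messing, {\em The crystals associated to Barsotti--Tate groups: with applications to abelian schemes}. Lecture Notes in Math. 264, Springer, 1972.

\bibitem{Mum} D.~Mumford, {\em Abelian varieties}. Oxford University Press, 1970.

\bibitem{NO} P.~Norman, F.~Oort, {\em Moduli of abelian varieties}. Ann. of Math. 112 (1980), 413--439.

\bibitem{Pet} A.~Petrov, {\em Rigid-analytic varieties with projective reduction violating Hodge symmetry}. Compos. Math. 157 (2021), 625--640.

\bibitem{PZ} A.~Petrov, B.~Zavyalov, {\em Formality for rigid-analytic spaces satisfying the weight-monodromy conjecture}. Preprint, 2026, arXiv:2607.14517.

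\bibitem{Ser} J.-P.~Serre, {\em Exemples de vari\'et\'es projectives en caract\'eristique $p$ non relevables en caract\'eristique z\'ero}. Proc. Nat. Acad. Sci. U.S.A. 47 (1961), 108--109.

\bibitem{ST} J.-P.~Serre, J.~Tate, {\em Good reduction of abelian varieties}. Ann. of Math. 88 (1968), 492--517.

\bibitem{Voi} C.~Voisin, {\em On the homotopy types of compact K\"ahler and complex projective manifolds}. Invent. Math. 157 (2004), 329--343.

\end{thebibliography}
\end{document}
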